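# Landau-Level Mixing and the Long-Time Hall Drift in a Static Random Potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time motion of a two-dimensional electron in crossed electric and magnetic fields and a static, smooth random potential. All Landau-level mixing is retained, and the fields and the disorder are held fixed. The electric force is assumed to exceed twice the largest random force. The electron then climbs the Landau ladder, and moves along the electric force, as $t^{2/5}$. The limit law is explicit and non-Gaussian. Its one parameter is given exactly by the golden rule. The only possible exceptions are states of finite density per unit area, and these are absent for impurities of random shape. In that case every state drifts with the Hall velocity of the clean system.

The integral quantum Hall effect is usually explained by the coexistence of localized and extended states in a broadened Landau level. The extended states make up the current lost by the localized ones.$^{1}$ At zero electric field much of this picture has been proved: localization in the band tails,$^{2}$ constancy of the Kubo conductance there,$^{3}$ and delocalization somewhere in each band.$^{4}$ Kumar$^{5}$ kept the electric field in the Hamiltonian and neglected the mixing of levels. He argued that every state then carries the Hall current of the clean system.

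Rigorous work at finite electric field has mainly concerned decaying potentials. Bound states are excluded when the electric force dominates,$^{6}$ and can occur otherwise.$^{7}$ For extended disorder, tunnelling between tilted Landau levels has been observed,$^{8}$ and a kinetic equation describes it as diffusion in energy.$^{9}$ Derivations of diffusion from the Schrödinger equation with static disorder have mostly needed a coupling that vanishes as the time grows.$^{10,11}$ A recent preprint treats the three-dimensional Anderson model at fixed weak disorder.$^{12}$ The exponent $2/5$ was predicted for classical particles in *time-dependent* random potentials,$^{13}$ and was proved for a Markov-chain model of that problem in dimensions above five.$^{14}$ We know of no limit law for the static crossed-field problem.

Here we remove the assumption of no mixing and show that (1) the Landau index divided by $t^{2/5}$ has an explicit limit law, (2) the displacement along the electric force obeys the same law, and (3) for impurities of random shape no state is left behind, and every state has the clean Hall velocity. The difficulty is that a large cyclotron orbit keeps crossing its own track for as long as its mean free time. The motion is therefore not Markovian on the scale of a collision.

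Take $\hbar=m=\omega_c=1$ and
$$H=H_0+V,\qquad H_0=\tfrac12(p_x+y)^2+\tfrac12p_y^2+Ex,\qquad E>0. \tag{1}$$
Write $r=(x,y)=g+\rho$, with cyclotron vector $\rho=(E-p_y,\,p_x+y)$ and guiding centre $g=(X,Y)$. These are two commuting canonical pairs. Up to a constant, $H_0=N+EX$, where $N=(|\rho|^2-1)/2=\sum_n nP_n$ is the Landau index. The free motion is
$$r(t)=g+vt+O_t\rho,\qquad v=(0,E), \tag{2}$$
with $O_t$ the clockwise rotation through $t$. Under $H$ one has $\dot X=-\partial_yV$ and $\dot Y=E+\partial_xV$.

Let $V$ be generated, covariantly under translations, by a stationary marked Poisson process, which we call the noise. We assume that $V(r)$ depends only on the noise within distance $1$ of $r$, and that $\mathbb EV=0$. We also assume that $V$ and each of its derivatives are bounded uniformly over all configurations. Put $C(r)=\mathbb E\,V(0)V(r)$, $S(q)=\int C(r)e^{-iq\cdot r}dr$, and, for integers $m\neq0$,
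$$w_m=w_{-m}=\frac1{2\pi^2E}\int\frac{S(q_1,m/E)\,dq_1}{\sqrt{q_1^2+m^2/E^2}},\qquad D=\frac1{\sqrt2}\sum_{m\ge1}m^2w_m. \tag{3}$$
Our remaining hypotheses are
$$2\sup|\nabla V|<E,\qquad w_1>0. \tag{4}$$
Since $S$ is entire, the second holds for every nonzero isotropic $C$.

The following example has *impurities of random shape*. Keep the Poisson points $a$ that have no neighbour within distance $1/2$, and set
$$V(r)=\sum_a\sum_k\omega_{a,k}\,h_k(r-a). \tag{5}$$
The $\omega_{a,k}$ are independent, identically distributed, bounded, centred and non-atomic. The real functions $h_k\in C_c^\infty(\{|r|<1/4\})$ are summable in every $C^m$ norm and span a dense subspace of $L^2$ of that disc. Here $S$ is proportional to $\sum_k|\hat h_k|^2>0$, so $w_1>0$.

A random operator is *covariant* if translating the noise conjugates it by the magnetic translation. Its mean then acts on the cyclotron factor alone. The trace of this mean is $\tau$, the usual trace per flux quantum,$^{3}$ so that $\tau(P_n)=1$. The evolution $\alpha_t(A)=e^{itH}Ae^{-itH}$ preserves covariance and $\tau$. It is thus unitary for the norm $\|A\|_2=\tau(A^*A)^{1/2}$. Probabilities below refer jointly to the disorder and to a measurement in the state $e^{-itH}\psi$.

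**Theorem.** *There is a covariant projection $Q$, commuting with $H$ and with $\tau(Q)<\infty$, such that the following holds. Let $\psi$ be a non-random unit vector and $\beta=\mathbb E\|Q\psi\|^2$. As $t\to\infty$, both $N(t)/t^{2/5}$ and $-Ex(t)/t^{2/5}$ converge in law to*
$$\beta\,\delta_0+(1-\beta)\,\frac{(4/25D)^{2/5}}{\Gamma(7/5)}\exp\Big(-\frac{4\,\xi^{5/2}}{25D}\Big)\,d\xi,\qquad \xi\ge0. \tag{6}$$
*If $\beta=0$, then $y(t)/t\to E$ in probability. For the model (5), $Q=0$.*

We derive this from eight assertions, (A)–(H). The first three control the motion at a high level for about one mean free time. The next four turn this into a diffusion equation valid for all polynomial times. The last bounds the time spent at lower levels.

Let $n$ be large and $R=\sqrt{2n}$. We write $a\prec a'$ if, for each $\epsilon>0$, $|a|\le n^\epsilon a'$ outside an event of probability $O(n^{-\infty})$. *Negligible* means $O(n^{-\infty})$, and $c>0$ denotes a small absolute constant.

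We use Weyl quantization $\mathrm{Op}$ in $z=(g,\rho)$, for which (2) is exact, and three standard facts.$^{15}$

- The norm of $\mathrm{Op}(a)$ is bounded by finitely many derivatives of $a$.
- The derivatives of $a$ are bounded by iterated commutators of $\mathrm{Op}(a)$ with $z$ (Beals' theorem).
- For symbols with bounded derivatives, composition and action on coherent states are local in phase space, up to rapidly decreasing tails.

Call a vector *localized* if its coherent-state amplitudes are $\prec(1+\mathrm{dist}(z,\mathcal C))^{-k}$ for all $k$, where $\mathcal C=\{g=0,\ |\rho|=R\}$. An example is $|n,0\rangle$, the $n$th level with a coherent guiding centre at the origin. Localized operators are defined in the same way, in both variables.

**(A)** *Let $\vartheta$ be a bounded non-random function. Uniformly for $|\rho|\asymp R$, and for $g$ and intervals $I$ in a polynomial range,*
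$$\int_I\vartheta(t)\,\partial^\alpha V(r(t;z))\,dt\prec(|I|/R)^{1/2}. \tag{7}$$

Let $\nu(\square)$ be the time spent during $I$ in a unit cell. If $|I|\le1$, then $\nu(\square)\le C/R$. Otherwise consider a column of cells at distance $d$ from the nearer side of the orbit. It is visited during two arcs of cyclotron phase, of total length at most $C(R(1+d))^{-1/2}$. At a fixed phase, $y$ advances by $2\pi E$ per period. Hence
$$\nu(\square)\le C(R(1+d))^{-1/2}, \tag{8}$$
while the whole column receives at most $C|I|(R(1+d))^{-1/2}$. In both cases $\sum\nu(\square)^2\le C|I|\log R/R$. The cells fall into finitely many classes, each giving independent centred contributions. Hoeffding's inequality and a polynomial net in $(z,I)$ give (7).

Now put $b=R^{1/50}$. Let $\zeta(g,|\rho|)$ be a smooth cutoff equal to $1$ within distance $b$ of $\mathcal C$ and to $0$ beyond $2b$. A *pulse* of length $L\le CR$ is a function $0\le\chi\le1$ equal to $1$ on $[0,L]$, with fixed smooth ramps on $[-1,0]$ and $[L,L+1]$. Let $U(I)$ be the interaction-picture propagator generated by $\mathrm{Op}[\zeta\chi V(r(t;z))]$, and let $Z(I)$ be the integral of this generator.

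**(B)** *One has*
$$\|U(I)-1\|\prec(|I|/R)^{1/2},\qquad\|U(I)-1+iZ(I)\|\prec|I|/R. \tag{9}$$
*All derivatives of the symbol of $U(I)$ are $\prec1$. For a complete pulse, $\|\mathrm{ad}_N^kU\|\prec1$ for every $k$. On localized vectors, the cutoff $\zeta$ has a negligible effect.*

For (9) we follow an idea of Black, Drogin and Hernández,$^{16}$ that cancellation in the first Dyson term controls the others. By (7), $\|Z(I)\|\le\sigma|I|^{1/2}$ with $\sigma=n^\epsilon R^{-1/2}$. Set $e(I)=U(I)-1+iZ(I)$. For the two halves of $I$,
$$e(I)=e(I')+e(I'')+(U(I'')-1)(U(I')-1).$$
For $|I|\le\sigma^2$ we have $\|e(I)\|\le C\sigma^2|I|$. Each doubling adds at most $2\sigma^2$ to $\|e(I)\|/|I|$, as long as $\|e\|\le\sigma|I|^{1/2}$ on the halves. Thus $\|e(I)\|\le C\sigma^2|I|\log n$ when $C\sigma|I|^{1/2}\log n\le1$. For longer intervals (9) follows from unitarity.

Call an operator family *regular* if it is polynomially Lipschitz, has norm $\prec1$, and has increments $\prec(|I|/R)^{1/2}$. Products of regular families are regular. So is $\int F\,dZ\,G$: successive dyadic Riemann sums on $I$ differ by $\prec|I|/R$, and $O(\log n)$ refinements suffice. Suppose the generator depends on a parameter and all parameter derivatives of $Z$ are regular. Then $\partial U=-iU\int U^*d(\partial Z)U$ shows inductively that all derivatives of $U$ are regular.

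By (7) this applies to translations of $z$, and Beals' theorem gives the symbol bounds. It also applies to the generator with symbol $\zeta\chi(t-s)V(r(t)-vs)$, whose complete propagator is $e^{isN}Ue^{-isN}$. This bounds $\mathrm{ad}_N^kU$. Finally, $U(I)$ preserves localization, so Duhamel's formula removes $\zeta$. This proves (B).

The central point is that the trailing half of the orbit effectively does not see what the leading half has seen. Let $t_-<s<t_+$, with $t_+-t_-\le CR$ and $\chi=1$ on $[t_-,t_+]$. Let $\mathcal P$ and $\mathcal F$ be conjugation by $U([t_-,s])$ and $U([s,t_+])$. Let $\mathbb E_\Sigma$ average over the noise in the stripe $\Sigma=\{|y-Es|\le2R\}$.

**(C)** *For a localized operator $A$ independent of that noise,*
$$\big\|\big(\mathbb E_\Sigma[\mathcal F\mathcal P]-\mathbb E_\Sigma\mathcal F\;\mathbb E_\Sigma\mathcal P\big)A\big\|_{HS}\prec n^{-c}\|A\|_{HS}+O(n^{-\infty}). \tag{10}$$

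Divide $\Sigma$ into regions and resample them one at a time, as in the Efron–Stein argument. The covariance in (10) becomes
$$\tfrac12\sum_j\mathbb E\,[\Delta_j\mathcal F\;\Delta_j\mathcal P].$$
Here $\Delta_j$ is the change caused by resampling region $j$, and in $\mathcal F$ the earlier regions have already been resampled. We use squares of side $b$, and put $\gamma=b^{-1/20}$.

A square that misses the disc $|r-vs|\le R+4b$ affects at most one of $\mathcal F,\mathcal P$, and contributes nothing. Of the other squares, merge those meeting $\{|x|\ge(1-\gamma^2)R\}$ into one region. It acts only while $|t-s|\le C\gamma R$, so by (9) it contributes $\prec\gamma$.

The leading and trailing halves of the orbit pass within $10b$ of each remaining square during intervals $I_1$ and $I_2$, of length at most $b^2$. Let $W_i$ be the change of potential during $I_i$, and let
$$Z_i=\mathrm{Op}(\zeta k_i),\qquad k_i(z)=\int_{I_i}W_i(r(t;z))\,dt.$$
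We claim that
$$\|Z_i\|\prec b^3/R,\qquad\|\Delta U(I_i)+iZ_i\|\prec b^4R^{-3/2}. \tag{11}$$
In Duhamel's formula, insert on both sides of $\mathrm{Op}[\zeta W_i(r(t))]$ a phase-space cutoff $\Xi(t)$ equal to $1$ within distance $b$ of its support. By (8),
$$\int_{I_i}\|\Xi(t)\varphi\|^2dt\le C\,\frac{b^3}{R}\,\|\varphi\|^2.$$
Write each of the two propagators in the formula as $1$ plus $O(\log n)$ dyadic step functions, up to an arbitrarily small power of $n$. The $j$th step function has $2^j$ steps, each of norm $\prec(2^{-j}b^2/R)^{1/2}$. Apply the last display on each step and sum. Replacing $\varphi$ by (propagator $-\,1$)$\varphi$ then gains a factor $\prec b^2/R$ in that display. Cauchy–Schwarz gives (11), and the same bounds hold on subintervals.

Only $O(R/b)$ squares have $s$, $t_-$ or $t_+$ in $I_1\cup I_2$. By (11) they contribute $\prec b^5/R$. Any other square contributes only if $I_1\subset[t_-,s]$ and $I_2\subset[s,t_+]$. With a total error $\prec b^5R^{-1/2}$, we may replace its term by
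$$-\tfrac12\,\mathcal A_3\,\mathbb E'[\mathrm{ad}Z_2\;\mathcal A_2\;\mathrm{ad}Z_1]\,\mathcal A_1 .$$
Here $\mathbb E'$ averages over the two samples in the square, and the conjugations $\mathcal A_i$ do not depend on these samples.

Regard Hilbert–Schmidt operators as functions of doubled variables. Then $\mathcal A_i$ has symbol derivatives $\prec1$ by (B), and $\mathrm{ad}Z_i$ has symbol $k_i(z)-k_i(z')$ where $\zeta=1$. By the composition formula it suffices to bound, in that region, finitely many derivatives of
$$\mathcal K=\mathbb E'\big[(k_2(z_2)-k_2(z_2'))(k_1(z_1)-k_1(z_1'))\big]=\iint\mathbb E'[W_2(r)W_1(r')]\,d\nu_2(r)\,d\nu_1(r').$$
The measure $\nu_i$ is the difference of the occupation measures of the trajectories $z_i$ and $z_i'$ during $I_i$. The covariance under the integral vanishes for $|r-r'|>2$. By (8), $\mathcal K$ and all its derivatives are therefore $O(b^2\gamma^{-2}R^{-2})$. Hence the squares with $|x|\le\gamma^3R$ contribute $\prec\gamma$ in total.

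For the other squares there is a cancellation. The covariance equals $2C(r-r')$ outside a boundary layer of bounded width, and that layer costs $O(b\gamma^{-2}R^{-2})$. Successive arcs of a trajectory are exact translates by $(0,2\pi E)$. Near a square with abscissa $x_0$ they are straight up to $O(b^3/R)$. Their slopes are $-\kappa$ during $I_1$ and $+\kappa$ during $I_2$, where $\kappa=x_0(R^2-x_0^2)^{-1/2}$.

Up to errors $O(b^5\gamma^{-2}R^{-3})$ in $\mathcal K$, then, $\nu_2$ is $(R^2-x_0^2)^{-1/2}$ times a difference of two Dirac combs in $y-\kappa x$, of equal period and weight. So $C*\nu_2$ is a periodic function of $y-\kappa x$, with mean zero and size $O(1/\gamma R)$. Its integral in $x$ along any segment of slope $-\kappa$ is $O(1/\gamma R|\kappa|)$. The measure $\nu_1$ consists of $O(b/\gamma)$ such segments, each of weight $O(1/\gamma R)$. Since $|\kappa|\ge\gamma^3$,
$$\mathcal K=O(b\gamma^{-6}R^{-2}).$$
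Interpolation with the earlier bound makes every derivative $O(b^{3/2}\gamma^{-4}R^{-2})$. The sum over $O(R^2/b^2)$ squares is $O(\gamma^6)$. This proves (C).

Let $p^{(L)}(n',n)$ be the mean probability of going from level $n$ to level $n'$ in a pulse of length $L$, without the cutoff $\zeta$. It equals $\tau(P_{n'}UP_nU^*)$, so the matrix is doubly stochastic. Let $G_s$ be the law at time $s$ of the walk on $\mathbb Z$ with jump rates $w_m$.

**(D)** *For $L\le CR$ and every $\epsilon>0$,*
$$\sum_{|n'-n|>n^\epsilon}\big(p^{(L)}(n',n)+p^{(L)}(n,n')\big)=O(n^{-\infty}). \tag{12}$$
*For $T\asymp R$,*
$$p^{(T)}(n+m,n)=G_{T/R}(m)+O(n^{-c}). \tag{13}$$

The bound (12) follows from the bounds on $\mathrm{ad}_N^kU$ and on its adjoint. Because of (12), power-law bounds on entries give power-law bounds on row and column sums.

For (13), define a *cut* of duration $\theta$, where $\theta$ is uniform on $[2,2+2\pi]$. The potential is ramped down, is left off for the time $\theta-2$, and an independent copy is then ramped up. By covariance, the averaged observable after the cut acts only on the cyclotron factor. Averaging over $\theta$ makes it diagonal in $N$. Transition matrices therefore multiply exactly across a cut.

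Changes during a bounded time cost $\prec R^{-1/2}$, by (9). On localized operators, $P_{n'}$ may be replaced by a projection of rank $n^\epsilon$. So (C) gives
$$p^{(L+L')}=p^{(L')}p^{(L)}+O(n^{-c}) \tag{14}$$
in the $\ell^1$ norm of each column near $n$.

Take $L=T/k$ with $k=\lceil n^{c/2}\rceil$. For $0<|m|\prec1$, (9) gives
$$p^{(L)}(n+m,n)=\int\frac{d^2q}{4\pi^2}\,S(q)\,|\hat\chi(m+Eq_2)|^2\,|\langle n+m|e^{iq\cdot\rho}|n\rangle|^2+O(n^\epsilon k^{-3/2}).$$
Only $|q|\prec1$ matters. The part of $e^{iq\cdot\rho}$ that raises $N$ by $m$ has the symbol $J_m(|q||\rho|)e^{-im\arg\rho}$, up to a constant phase. On discs of radius $R^{1/8}$ centred on $|\rho|=R$, this is a function of one linear coordinate, with errors $\prec R^{-3/4}(1+|q|R)^{-1/2}$ in all derivatives. Functions of one linear coordinate compose pointwise. So the squared matrix element is $\langle n|\mathrm{Op}(J_m^2)|n\rangle$, up to $\prec R^{-3/4}(1+|q|R)^{-1}$.

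The range $|m+Eq_2|>1/2$ contributes $\prec1/R$. In the rest we use
$$J_m(s)^2=\frac{1+(-1)^m\sin2s}{\pi s}+O(|m|^Cs^{-2}).$$
By stationary phase in $q_1$, the oscillating term gains a factor $\prec R^{-1/2}$. Also $\int|\hat\chi|^2=2\pi L+O(1)$ and $\int|\omega||\hat\chi(\omega)|^2d\omega=O(\log L)$. Hence
$$p^{(L)}(n+m,n)=(L/R)\,w_m+O(n^\epsilon k^{-3/2}).$$
The diagonal entry follows by normalization. Multiplying $k$ such matrices and using (14) proves (13).

**(E)** *A state localized at time $t_0$ lies in $\{y\ge Et_0-2R\}$ at all later times, up to a negligible error.*

Fix $t=t_0+s$. In the interaction picture $y(t)=Et+\ell$, where $\ell=Y+(O_t\rho)_2$. Initially $\ell\ge-5R/4$, up to a negligible error. Put $L=Es+R/2$ and $\lambda=L^{-1/2}$. Truncate the Fourier transform of $V$ smoothly at $|q|=L^{1/4}$; this costs $O(L^{-\infty})$.

Conjugation by $e^{-\lambda\ell}$ shifts the argument of $V$ by an imaginary vector of length at most $2\lambda$. The conjugated propagator thus has norm at most $\exp(2\lambda s\sup|\nabla V|+C\lambda^2s)$. By (4), the amplitude for $\ell$ to fall by $L$ is $O(e^{-\sqrt L/C})$. This proves (E).

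We now pass to long times. Let $\varrho$ be the reduced density matrix of $\psi$ on the cyclotron factor. The law of $N(-t)$ is $\mu_t(n)=\tau(P_n\alpha_t(\varrho))$. Complex conjugation combined with $y\to-y$ reverses time and preserves $N$, the $w_m$ and our hypotheses. It therefore suffices to study $\mu_t$ for $t\ge0$.

Let $U_{\rm on}$ be the Schrödinger propagator of an initial ramp, and put $\tilde N=U_{\rm on}NU_{\rm on}^*$. Let $u_t$ be the law of $\tilde N(-t)$. Equivalently, $u_t(n)$ is the mean of the observable $\varrho$ at time $t$, when the electron starts in $|n,0\rangle$ before the ramp. Since $N+\chi V$ changes at a bounded rate,
$$\|\tilde N-N\|\le C,\qquad\|N(t)-N(s)\|\le C(1+|t-s|). \tag{15}$$
All estimates in (F)–(H) are uniform in $\varrho$.

Fix a compact interval $J\subset(0,\infty)$ and put $T=20\sqrt{2n\max J}/E$. Let $t_0=0$ and $t_j=t_{j-1}+T+\theta_j$, with independent $\theta_j$ as above. Define
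$$p_k=\mathbb E_\theta\,p^{(t_k-\theta_k)},\qquad B_k=\sum_{k_1+\dots+k_l=k}(-1)^{l-1}p_{k_l}\cdots p_{k_1}.$$
Then $B_1=p^{(T)}$. For $k\ge2$, $B_k$ has zero row and column sums. We treat $u_t$ as a row vector.

**(F)** *For $k\ge2$, the columns of $B_k$ with index in $nJ$ are $O(n^{-c})$. Given $K$, there is an $M$ such that, for $T\le s\le2n^K$ and at every level in $nJ$,*
$$\mathbb E_\theta\,u_{s+t_M}=\sum_{k=1}^M\mathbb E_\theta\,u_{s+t_{M-k}}B_k+O(n^{-K-3}). \tag{16}$$

On each interval $[t_j-\theta_j,t_j]$ write "uncut = cut + difference". Expand from $j=1$, stopping at the first cut. This gives the sum in (16) exactly, and a remainder with differences at all of $t_1,\dots,t_M$. Likewise $B_k$ is the term with differences at $t_1,\dots,t_{k-1}$.

To estimate the remainder, use the truncated dynamics up to time $t_M+T/2$. By (E) and Duhamel's formula, in the later evolution we may delete all noise with $y\le Et_M+2R$. A cut at $t_j$ can now be realized by resampling only the stripe $\Sigma_j=\{|y-Et_j|\le2R\}$, because no other noise is seen both before and after it.

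Condition on the $\theta_j$ and on the noise outside the stripes. Each stripe affects only the times within $T/2$ of its own $t_j$, so the average factorizes. The remainder becomes a product of $M$ differences, each $\prec n^{-c}$ on localized operators by (9) and (10). On such operators the final observable may be replaced by one of Hilbert–Schmidt norm at most $n$. The remainder is thus $\prec n^{1-cM}$, which proves (16). For $B_k$ the final observable has Hilbert–Schmidt norm $\prec1$, and one difference suffices.

Put $\mathcal Lf=D\,(\xi^{-1/2}f')'$ and $f_n(k)=f(k/n)$.

**(G)** *If $f$ is smooth and supported in the interior of $J$, then for $0\le t\le n^K$*
$$\Big|u_t(f_n)-u_0(f_n)-n^{-5/2}\!\int_0^t\!u_s\big((\mathcal Lf)_n\big)ds\Big|\le Cn^{-c}\Big(1+n^{-5/2}\!\int_0^t\!u_s(nJ)\,ds\Big). \tag{17}$$

The errors in (13) are much larger than the mean change of level per block, which is of order $1/n$. We absorb them in a corrector, as in homogenization. Let $B=\sum_{k\le M}B_k$ and $\nabla\varphi(l)=\varphi(l+1)-\varphi(l)$. The row and column sums of $B$ are exactly $1$. Therefore
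$$(B-1)\varphi(k)=(a\nabla\varphi)(k)-(a\nabla\varphi)(k-1),$$
where
$$a(k,l)=\sum_{i\le k,\ j>l}B(i,j)\quad(k\le l),\qquad a(k,l)=\sum_{i>k,\ j\le l}B(i,j)\quad(k\ge l).$$
Consider rows or columns with index in $nJ$. Every jump in these sums has its upper end at a high level. So (12) shows that $a$ has bandwidth $n^\epsilon$, up to negligible terms. By (13) and (F),
$$a(k,l)=a_s(k-l)+O(n^{-c}),\qquad s=T/\sqrt{2k},$$
where $a_s(j)=\sum_{m>|j|}(m-|j|)G_s(m)$ has the Fourier transform
$$\hat a_s(\phi)=\frac{1-\exp\big[-s\sum_{m\ne0}w_m(1-\cos m\phi)\big]}{2-2\cos\phi}.$$
This function is smooth, and it is strictly positive because $w_1>0$. Its value at $0$ is $TDk^{-1/2}$.

The rapidly decreasing Fourier coefficients of $1/\hat a_s$ thus give a banded right inverse of $a$, with error $O(n^{-c})$ on $\ell^\infty$. Finitely many Neumann iterations then solve
$$(a\eta)(k)=TDk^{-1/2}f'(k/n)/n$$
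to any prescribed power of $n$. The solution is supported inside $nJ$ and satisfies $\eta(k)=f'(k/n)/n+O(n^{-1-c})$. Its sum is $O(n^{-c})$. We make the sum vanish by subtracting an $O(n^{-c})$ multiple of the solution obtained with a fixed positive bump in place of $f'$. Then $\varphi(k)=\sum_{l<k}\eta(l)$ is supported in $nJ$, and
$$\varphi=f_n+O(n^{-c}),\qquad(B-1)\varphi=Tn^{-5/2}\big[(\mathcal Lf)_n+O(n^{-c})1_{nJ}\big]+O(n^{-K-3}).$$

Since $\nabla\varphi=O(1/n)$, the functions $B_1\varphi-\varphi$ and $B_k\varphi$, $k\ge2$, are $O(n^{\epsilon-1})$. Apply (16) to $\varphi$ and integrate over $T\le s\le T+t$. The time shifts leave only boundary terms:
$$\int_0^tu_s\big((B-1)\varphi\big)ds=\mathbb E_\theta\int_{T+t_{M-1}}^{T+t_M}(u_{t+s}-u_s)(\varphi)\,ds+O(Tn^{\epsilon-1}).$$
By (15) the right side is $T[u_t(f_n)-u_0(f_n)+O(n^{-c})]$. This proves (G).

**(H)** *For all $t>0$ and $n=2^j$,*
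$$\frac1t\int_0^t\mu_s([n,2n))\,ds\le C\big[(n\,t^{-2/5})^{1/2}+n^{-1/2}\big]. \tag{18}$$

Suppose first that $t\le n^{13}$. Fix a smooth $\omega$ with $1_{[1,2]}\le\omega\le1_{[1/2,4]}$. Put $m_i=t^{-1}\int_0^tu_s(\omega_{2^i})\,ds$, and choose $j_*$ with $2^{j_*}\asymp t^{2/5}$. We may assume that $j$ is large and $j\le j_*$.

The function $\omega-(2^{-1}+2^{-5/2})\omega_2+2^{-7/2}\omega_4$ is orthogonal to $1$ and to $\xi^{3/2}$. It therefore equals $\mathcal Lf$ for some $f\in C_c^\infty(0,\infty)$. By (17), for a fixed $i_0$,
$$\big|m_i-(2^{-1}+2^{-5/2})m_{i+1}+2^{-7/2}m_{i+2}\big|\le C2^{5(i-j_*)/2}+C2^{-ci}\sum_{|l-i|\le i_0}m_l.$$
Solving downward from $j_*$, with $0\le m_i\le1$, gives
$$m_j\le C2^{j-j_*}+C2^{-cj}\sum_{i\ge j-i_0}2^{j-i}m_i.$$
Iterating $\lceil2/c\rceil$ times yields $m_j\le C2^{(j-j_*)/2}+Cn^{-2}$, and likewise for the neighbouring shells. By (15), spectral projections of $N$ and $\tilde N$ on sets $n/2$ apart have a product of norm $O(1/n)$. So for $t\le n^{13}$, (18) holds with $n^{-2}$ in place of $n^{-1/2}$.

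Apply this bound with $t_*=n^{13}$ and $\varrho=\Pi/n$, where $\Pi=1_{[n,2n)}(N)$. We obtain
$$\Big\|\frac1{t_*}\int_0^{t_*}\alpha_s(\Pi)\,ds\Big\|_2^2\le\frac2{t_*}\int_0^{t_*}\tau(\Pi\,\alpha_s\Pi)\,ds\le\frac Cn. \tag{19}$$
By unitarity the same bound holds on every interval of length $t_*$. Since $\|\varrho\|_2\le1$ for any density matrix, (18) follows for $t\ge t_*$.

We can now prove (6). By the mean ergodic theorem, the forward and backward time averages of $P_{<n}$ converge in $\|\cdot\|_2$ to the same invariant operator $\bar P_{<n}$. By (19), these operators increase to an invariant $Q$ with $0\le Q\le1$ and $\|Q\|_2<\infty$. Invariance gives $\tau(Q^2P_{<n})=\tau(Q^2\bar P_{<n})$. Letting $n\to\infty$ gives $\tau(Q^2(1-Q))=0$. So $Q$ is a projection of finite trace, and $\beta=\tau(\varrho Q)$.

Consider the law of $N/\Lambda$ under $\mu_{s\Lambda^{5/2}}$, as $\Lambda\to\infty$. By (15), $\mu$ and $u$ have the same limits. Summing (17) for $f=\omega$ over dyadic $n\ge A\Lambda$ bounds the mass above $2A$ by $CsA^{-5/2}+o(1)$. Also (17) gives asymptotic equicontinuity in $s$. Along subsequences, the laws therefore converge for every $s$ to probability measures $\bar\mu_s$ on $[0,\infty)$, with
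$$\bar\mu_s(f)=\int_0^s\bar\mu_{s'}(\mathcal Lf)\,ds',\qquad f\in C_c^\infty(0,\infty).$$
By (18), the time-averaged mass between the levels $n_1$ and $\xi\Lambda$ is $O(\xi^{1/2}+n_1^{-1/2})$. The time-averaged mass below $n_1$ tends to $\tau(\varrho\bar P_{<n_1})$. Hence $\int_0^s\bar\mu_{s'}(\{0\})\,ds'=\beta s$.

Now take $f=\xi^{5k/2}$, cut off smoothly near $0$ and $\infty$. Uniformly in the cutoffs, $|\mathcal Lf|\le C\xi^{5(k-1)/2}$. Moreover
$$\mathcal L\,\xi^{5k/2}=\tfrac{25D}4\,k\big(k-\tfrac35\big)\,\xi^{5(k-1)/2}.$$
Induction and dominated convergence give
$$\bar\mu_s(\xi^{5k/2})=(1-\beta)\Big(\frac{25Ds}4\Big)^k\frac{\Gamma(k+2/5)}{\Gamma(2/5)},\qquad k\ge1. \tag{20}$$
These moments determine the law of $\xi^{5/2}$, and at $s=1$ they are those of (6). This is the main result.

The commuting observables $EX$ and $N$ add up to $H-V$ plus a constant, so their sum stays tight. Also $x-X=\rho_1$ is of order $\sqrt N$. Thus $-Ex(t)/t^{2/5}$ has the same limit law.

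Next let $\beta=0$, and put $F_\delta=\delta^{-1}\int_0^\delta\partial_xV(r(s))\,ds$. The true and free evolutions differ by $O(\delta)$ in a time $\delta$, so
$$Y(t)-Y-Et=\int_0^t\alpha_s(F_\delta)\,ds+O(\delta t+\delta).$$
By (7), with probability tending to one, the symbol of $F_\delta$ and its derivatives tend to zero on $\{|g|\le s^2,\ s^{1/10}\le|\rho|\le s\}$ as $s\to\infty$. By (6) and the boundedness of $\dot g$, the state concentrates on this set. Hence $\mathbb E\|F_\delta e^{-isH}\psi\|^2\to0$. Letting $t\to\infty$ and then $\delta\to0$ gives $Y(t)/t\to E$, and so $y(t)/t\to E$.

It remains to show that $Q=0$ for the model (5). We have $i[H,Y]\ge E/2$, with a bounded second commutator, so the spectrum is purely absolutely continuous by Mourre's theorem.$^{17}$ Let $h$ be one of the $h_k$, placed on the impurity nearest the origin. Let $\Delta$ be a disc containing the closed disc of that impurity in its interior.

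By elliptic regularity $1_\Delta(H-i)^{-1}$ is Hilbert–Schmidt, so trace-class scattering theory applies.$^{18}$ It states that the wave operators $\Omega_\pm$ of the pair $(H+\varepsilon h,H)$ exist and are complete. It also states that, for almost every $\lambda$, the scattering matrix is
$$\mathcal S(\lambda)=1-2\pi i\varepsilon\,\Gamma(\lambda)\,h\,\big(1+\varepsilon\mathcal M(\lambda)h\big)^{-1}\Gamma(\lambda)^*. \tag{21}$$
Here $\mathcal M(\lambda)=1_\Delta(H-\lambda-i0)^{-1}1_\Delta$, and $\Gamma(\lambda)$ maps $L^2(\Delta)$ to the fibre of $H$ at energy $\lambda$.

Along a fixed subsequence of times, the forward and backward averages of each $P_{<n}$ almost surely converge strongly to a common limit. The marks are non-atomic. By Fubini's theorem, this property therefore holds almost surely for $V+\varepsilon h$ too, along a sequence $0\ne\varepsilon\to0$. The definition of the wave operators then gives $\Omega_\pm^*Q(V+\varepsilon h)\Omega_\pm=Q(V)$ for both signs. So $Q$ commutes with $\mathcal S$.

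Letting $\varepsilon\to0$ in (21) gives
$$\mathcal M_Q\,h\,\mathcal M_{1-Q}=0,\qquad\text{where }\ \mathcal M_Q(\lambda)=\Gamma(\lambda)^*Q(\lambda)\Gamma(\lambda).$$
The ranges of $\mathcal M_Q$ and $\mathcal M_{1-Q}$ consist of solutions $\varphi$, $\varphi'$ of $H\varphi=\lambda\varphi$ in $\Delta$. The $h_k$ span a dense subspace, so $\bar\varphi\varphi'=0$ on the disc of the impurity. By unique continuation, one of the two ranges is trivial.

The energy sets $\{\mathcal M_Q\ne0\}$ and $\{\mathcal M_{1-Q}\ne0\}$ are thus disjoint up to a null set. By unique continuation again, they do not depend on $\Delta$. Translations along $y$ leave them unchanged and are ergodic, so the sets are non-random. Translations along $x$ shift them by arbitrary amounts, so each is null or of full measure. The second is not null, because $\tau(Q)<\infty=\tau(1)$. The first is therefore null, and $Q=0$. This completes the proof of the Theorem.

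These results change the interpretation of the uniform Hall current. Without mixing, $N$ is conserved and the electron cannot move far along the electric force. With mixing, however weak, the model (5) empties every fixed Landau level. The clean Hall velocity emerges because the growing orbit averages out the random force. The ratio of the longitudinal to the Hall displacement falls off as $t^{-3/5}$. The choice $\varrho=P_{<\nu}/\nu$ describes $\nu$ initially filled levels. There the occupations per unit area are self-averaging, so (6) gives their profile in almost every sample.

A final observation concerns the hypotheses. Some randomness is needed, even without mixing. For $V=\lambda\cos x$, the Hamiltonian projected on the lowest level is $EX+\lambda e^{-1/4}\cos X$, and the drift velocity $E-\lambda e^{-1/4}\sin X$ depends on the state. The projected current operator of Ref. 5 omits this contribution of $\partial_xV$. Also, the first condition in (4) excludes closed equipotentials. Our theorem therefore does not address the plateaus of linear response, and it is consistent with localization at $E=0$. We have not proved (6) for weaker electric fields, nor determined the fluctuations of $y(t)-Et$.

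In conclusion, an electron in crossed fields and static smooth disorder satisfying (4) gains energy and moves along the electric force as $t^{2/5}$, with the law (6) and the constant (3). This holds at fixed disorder and with all Landau levels mixed. For impurities of random shape it holds for every initial state, and every state has the Hall velocity of the clean system.
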